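# Every stable Hamiltonian Reeb flow in dimension three has a Birkhoff section

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Reeb flow of every stable Hamiltonian structure on a closed 3-manifold admits a Birkhoff section, with no genericity or nondegeneracy hypothesis. This includes every contact form. As a consequence, every contact form on a closed connected 3-manifold has two or infinitely many simple Reeb orbits. The main tool is a sharp action–linking inequality for arbitrary invariant measures.

## 1. Introduction

A *stable Hamiltonian structure* (SHS) on a closed oriented 3-manifold $M$ is a smooth 1-form $\lambda$ together with a smooth closed 2-form $\omega$ such that $\lambda\wedge\omega>0$ and $d\lambda=f\omega$ for some function $f$. Its Reeb field $X$ is defined by $\iota_X\omega=0$ and $\lambda(X)=1$. The function $f$ is a first integral. Contact forms are the case $\omega=d\lambda$.

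A *Birkhoff section* is a compact immersed surface whose interior is embedded and transverse to $X$, whose boundary (possibly empty) covers periodic orbits, and which meets every orbit in bounded time. It is *$\partial$-strong* if, over each boundary orbit, it also defines a section of the linearized flow on normal directions.

### Previous results

- Cardona and Rechtman [CR, Theorem 1] construct Birkhoff sections for SHS that are $C^2$-close to a strongly contact nondegenerate SHS with nonconstant slope in each integrable region. They deduce existence for a $C^1$-open and $C^1$-dense set of SHS, and note that their method does not give $C^\infty$-density.
- For contact forms, Birkhoff sections exist for a $C^\infty$-open and dense set [CDHR, CM]. Both proofs use the broken books of [CDR]. Without genericity, existence was known for special classes, such as dynamically convex flows on $S^3$ [HWZ] and geodesic flows of closed orientable surfaces [AM].
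- A contact form on a closed connected 3-manifold has two or infinitely many simple orbits if it is nondegenerate [CDR], or if $c_1(\ker\lambda)$ is torsion [CHHL2]. The general case is listed as open in [Hu3, §1.5].

### New results

**Theorem A.** *The Reeb flow of every SHS on a closed 3-manifold admits a $\partial$-strong Birkhoff section. In particular, so does the Reeb flow of every contact form.*

Every such flow is therefore carried by a rational open book, so all hypotheses in [CR, Theorem 1] can be dropped.

In the next statement, $T(\gamma)$ is the period of $\gamma$. The number $\ell_\eta(\gamma)$, defined in §2, is the linking number of $\gamma$ with a null-homologous invariant measure $\mu$, computed with a "spanning surface" $\eta$.

**Theorem B.** *Let $\lambda$ be any contact form on a closed 3-manifold $M$, and put $V=\int_M\lambda\wedge d\lambda$. Let $\mu\ge0$ be a finite invariant measure with a primitive $\eta$. Then*
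$$\sup_{\gamma\text{ periodic}}\frac{\ell_\eta(\gamma)}{T(\gamma)}\ \ge\ \frac{\mu(M)}{V}.$$

Equality holds for $\mu=\lambda\wedge d\lambda$ and $\eta=\lambda$.

**Corollary C.** *Every contact form on a closed connected 3-manifold has exactly two or infinitely many simple Reeb orbits.*

**Corollary D.** *An aperiodic SHS Reeb flow on a closed connected 3-manifold has a global section. No such flow exists on a hyperbolic torus bundle. Moreover, the classification in [CR, Theorem 4] of flows with finitely many periodic orbits holds without nondegeneracy.*

The second assertion answers the question in [CR, §3.5].

### Method and credit

If there is no Birkhoff section, duality gives an invariant measure that links trivially with every periodic orbit (§2). We smooth a primitive of this measure (§3) and add it to the contact form. This increases the volume but barely changes the actions of short orbits, contradicting the Weyl law (§4). For a general SHS, we must also treat invariant tori of irrational slope (§§5–6).

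The duality comes from Schwartzman [S] and Fried [Fri], and its formulation through linking from [G, BHS, CDHR]. Comparing Weyl laws along a deformation is Irie's idea [I]. Hutchings [Hu2] combined it with inflation to prove an inequality like Theorem B for certain symplectic surfaces. The use of a rational rotation number at infinity in §6 follows [L2] and [CR, §4].

## 2. Linking and duality

In §§2–3, $X$ is a nowhere vanishing vector field on $M$ preserving a positive volume form $\Omega$. Measures are finite, Borel and invariant. We regard them as distributional 3-forms, so that $\int\beta\wedge\iota_X\mu=\int\beta(X)\,d\mu$. A *primitive* of $\mu$ is a distributional 1-form $\eta$ with $d\eta=\iota_X\mu$.

A *link* is a finite, possibly empty, union of periodic orbits. Let $N\subset M$ be a compact invariant 3-dimensional submanifold and $L\subset\operatorname{int}N$ a link. Write $N_L$ for the blow-up that replaces each component of $L$ by its torus of normal directions. The field $X$ extends smoothly to $N_L$, tangent to the boundary.

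A *positive form for $N$* is a closed 1-form $\beta$ on some $N_L$ with $\beta(X)>0$ everywhere. We use the following standard criterion ([Fri], [CDHR, §3]).

> If there is a positive form for $M$, then $X$ has a $\partial$-strong Birkhoff section.

The section is obtained by making $[\beta]$ rational and blowing down a fibre of the resulting fibration.

An *angular form* for a simple periodic orbit $\gamma$ is a smooth 1-form $\beta$ on $M_\gamma$ that is closed near the boundary and has period $1$ on the positive meridian. Then $d\beta$ extends smoothly to $M$, and $-d\beta$ is Poincaré dual to $\gamma$. For a possibly signed measure $\mu$ with primitive $\eta$, define
$$\ell_\eta(\gamma)=\int_{M_\gamma}\beta(X)\,d\hat\mu-\int_M\eta\wedge d\beta, \tag{1}$$
where $\hat\mu$ is any invariant lift of $\mu$.

The lift does not matter, because the flow on the boundary torus has a unique rotation number. The form $\beta$ does not matter either. Two choices differ by $\alpha+dh$, with $\alpha$ smooth on $M$ and $h$ smooth on $M_\gamma$, and both terms contribute zero to (1).

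The number $\ell_\eta(\gamma)$ is linear in $\eta$, depends only on $\eta$ near $\gamma$, and is unchanged by adding an exact current. For smooth $\eta$, Stokes' theorem gives
$$\ell_\eta(\gamma)=\int_M\beta\wedge d\eta-\int_M\eta\wedge d\beta=\int_\gamma\eta. \tag{2}$$
The second equality holds for every smooth 1-form. We extend $\ell_\eta$ linearly to multiple covers.

**Proposition 2.1.** *If there is no positive form for $M$, then some invariant probability measure $\mu$ has a primitive $\eta$ with $\ell_\eta(\gamma)=0$ for every periodic orbit $\gamma$.*

*Proof.* For a link $L$, the asymptotic cycles of invariant probability measures on $M_L$ form a compact convex subset of $H_1(M_L;\mathbb R)$. This set contains $0$. Otherwise some closed form would have positive integral against all these measures, and a long time average of it would be a positive form.

Let $K_L$ be the set of projections to $M$ of those measures whose asymptotic cycle is zero. These sets are nonempty and compact, and they decrease as $L$ grows. Choose $\mu\in\bigcap_LK_L$. Since $\mu\in K_\emptyset$, it has a primitive $\eta$.

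Suppose $\sum b_j[\gamma_j]=0$ in $H_1(M;\mathbb R)$. Put $L=\bigcup\gamma_j$ and choose angular forms $\beta_j$. Then $\sum b_j\,d\beta_j=d\alpha$ with $\alpha$ smooth on $M$, so $\sum b_j\beta_j-\alpha$ is closed on $M_L$. Using a lift $\hat\mu$ with zero asymptotic cycle,
$$\sum b_j\,\ell_\eta(\gamma_j)=\int\Big(\sum b_j\beta_j-\alpha\Big)(X)\,d\hat\mu=0.$$
Hence $\ell_\eta$ is given by a class in $H^1(M;\mathbb R)$. Subtract a closed form in this class from $\eta$. ∎

## 3. Smoothing a primitive

Let $\mu\geq0$. Put $a(p)=\mu(\gamma)/T(\gamma)$ if $p$ lies on a simple periodic orbit $\gamma$, and $a(p)=0$ otherwise. In a flow box $\mu=dt\otimes\nu$, and $a(p)$ is the atom of $\nu$ at $p$. Points and orbits with $a>0$ are called *charged*. There are countably many charged orbits.

We say that arcs $J_n$ *shrink transversally to $p$* if they converge to $p$, their lengths tend to $0$, and their unit tangents converge uniformly to a vector not parallel to $X(p)$.

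**Proposition 3.1.** *Let $\eta$ be a primitive of $\mu\ge0$, and let $\kappa>0$. There exist smooth 1-forms $\eta_\delta$, smooth functions $m_\delta\ge0$, a bounded Borel function $g$ and a constant $C$ with the following properties. Define*
$$d\eta_\delta=\iota_{Y_\delta}\Omega,\qquad W_{\delta,s}=\frac{X+sY_\delta}{1+sm_\delta}\quad(s\ge0).$$
*Then, as $\delta\to0$ and uniformly in $s$:*

**(a)** *$W_{\delta,s}\to X$ uniformly, and $\int\eta_\delta\wedge\sigma\to\int\eta\wedge\sigma$ for every smooth closed 2-form $\sigma$. On a compact set disjoint from $\operatorname{supp}\mu$, both $m_\delta$ and $Y_\delta$ eventually vanish.*

**(b)** *$|\eta_\delta(W_{\delta,s})|\le C$. If $p$ is uncharged, then $g$ is continuous at $p$, and $\eta_\delta(W_{\delta,s})(x)\to g(p)$ as $(x,\delta)\to(p,0)$.*

**(c)** *If $J_n$ shrink transversally to $p$ and $\delta_n\to0$, then $\limsup|\int_{J_n}\eta_{\delta_n}|\le C$. This limit is $0$ if $p$ is uncharged.*

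**(d)** *Suppose that $\delta_n\to0$ and that closed orbits $\gamma_n$ of $W_{\delta_n,s_n}$ converge, with their periods, to a closed orbit $\gamma$ of $X$. Then*
$$\limsup\Big|\int_{\gamma_n}\eta_{\delta_n}-\ell_\eta(\gamma)\Big|\le\kappa\,T(\gamma).$$
*This limit is $0$ if $\gamma$ is uncharged.*

By (a) and Arzelà–Ascoli, any sequence of closed orbits of $W_{\delta_n,s_n}$ with bounded periods has a subsequence as in (d).

*Proof.* Fix a metric, a global frame $e_1,e_2,e_3$, a finite cover by flow boxes $B_j$, and a subordinate partition of unity $\chi_j$. On $B_j$, use positively oriented coordinates $(t_j,z_j)$ with $z_j\in\mathbb C$ and $X=\partial_{t_j}$. The symbol $C_0$ denotes constants that depend only on $X$ and these choices.

Fix $a_0>0$ so small that $C_0a_0\le\kappa$ for the final constant $C_0$ below. Call an orbit *heavy* if $a>a_0$. Periods are bounded below, so there are finitely many heavy orbits. Write $\mu=\mu'+\mu''$, where $\mu''$ is the restriction to them. The weight function $a'$ of $\mu'$ is at most $a_0$ and vanishes on heavy orbits.

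**Step 1: the heavy orbits.** The linearized return map of a heavy orbit of period $T$ is conjugate to a rotation, or equals $\pm e^{TA}$ where $A$ has real eigenvalues. Floquet theory therefore gives positively oriented tubular coordinates $(t,r,\theta)$, with $t\in\mathbb R/T\mathbb Z$ and $r\le2$, and a constant $\varpi$, such that $\varphi=\theta-\varpi t$ satisfies
$$X=\partial_t+O(r),\qquad d\varphi(X)=b(\varphi)+O(r). \tag{3}$$
Here either $b\equiv0$, or $\varpi T\in\pi\mathbb Z$ and $b$ is a smooth $\pi$-periodic function with a zero. We take the tubes disjoint. The field $Z=\partial_t+\varpi\partial_\theta$ satisfies $d\varphi(Z)=0$ and $|Z-X|=O(r)$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Summing over the tubes, set
$$\eta''=\frac a{2\pi}(1-\chi(r))\,d\varphi,\qquad \sigma_0=\frac a{2\pi}\,d\chi(r)\wedge d\varphi,\qquad\eta'=\eta-\eta''.$$
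Then $d\eta''=\iota_X\mu''-\sigma_0$ and $d\eta'=\iota_X\mu'+\sigma_0$.

**Step 2: a local form for $\eta'$.** On $B_j$ write $\mu'=dt_j\otimes\nu_j$, and put
$$\alpha_j=\frac1{2\pi}\int d\arg(z_j-w)\,d\nu_j(w).$$
Since $d\alpha_j=\iota_X\mu'$, we have $\eta'=\alpha_j+du_j+(\text{smooth})$ for some distribution $u_j$. Replace $\eta'$ by $\eta'-d\sum\chi_ju_j$. This changes $\eta$ only by an exact current. On $B_i$ we now have
$$\eta'=\alpha_i+d\sum_j\chi_j(u_i-u_j)+(\text{smooth}).$$

Fix $p\in B_i$ and a small disc $\Delta$ about $z_i(p)$. Near $p$, write $z=z_i$ and $z_j=\psi_j(z)$, where $\psi_j$ preserves orientation. For $z\ne w$ in $\Delta$, the quotient $(\psi_j(z)-\psi_j(w))/(z-w)$ lies in a fixed half-plane. Its argument has a smooth branch $2\pi k_j(z,w)$ with $|k_j|\le1$ and $|d_zk_j|\le C_0/|z-w|$.

Comparing $\alpha_i$ with $\alpha_j$ shows that $u_i-u_j=\int_\Delta k_j\,d\nu_i+(\text{smooth})$ near $p$. Thus, near $p$,
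$$\eta'=\int_\Delta\xi_w\,d\nu_i(w)+(\text{smooth}),\qquad \xi_w=\frac{d\arg(z-w)}{2\pi}+d\sum_j\chi_jk_j(z,w). \tag{4}$$
The forms $\xi_w$ satisfy
$$|\xi_w|\le\frac{C_0}{|z-w|},\qquad|\xi_w(X)|\le C_0,\qquad\Big|\int_J\xi_w\Big|\le C_0. \tag{5}$$
The last bound holds for any arc $J$ near $p$ that misses $\{z=w\}$ and on which some real linear function of $z$ is strictly monotone. Such an arc projects to the complement of a ray from $w$, so the argument changes by at most $2\pi$.

**Step 3: smoothing.** Put $\Phi_v(x)=\exp_x(\sum v_ie_i)$. Choose a smooth compactly supported probability density $\varrho$ on $\mathbb R^3$, and set
$$S_\delta=\int\Phi_{\delta v}^*\,\varrho(v)\,dv.$$
This operator commutes with $d$. It is smoothing, because $v\mapsto\Phi_v(x)$ is a local diffeomorphism. Cartan's formula gives $S_\delta\sigma_0-\sigma_0=d\zeta_\delta$ with $\zeta_\delta\to0$ smoothly. Define
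$$\eta'_\delta=S_\delta\eta'-\zeta_\delta,\qquad S_\delta\mu'=m'_\delta\,\Omega,\qquad d\eta'_\delta=S_\delta(\iota_X\mu')=\iota_{Y'_\delta}\Omega.$$
Since $\mu'\ge0$ and $|\Phi_{\delta v}^*X-X|\le C_0\delta$,
$$|Y'_\delta-m'_\delta X|\le C_0\,\delta\,m'_\delta. \tag{6}$$

The $\varrho$-average of $|z(\Phi_{\delta v}(x))-w|^{-1}$ is at most $C_0/\delta$. Also $D\Phi_{\delta v}X=X+O(\delta)$. So (5) gives $\delta|S_\delta\xi_w|\le C_0$ and $|(S_\delta\xi_w)(X)|\le C_0$. If $J_n$ shrink transversally to $p$, then for large $n$ the third bound in (5) applies to $\Phi_{\delta_nv}(J_n)$ for almost every $v$.

Insert these bounds in (4) and let $\Delta$ shrink, so that $\nu_i(\Delta)\to a'(p)$. Put $g'=\limsup_{\delta\to0}\eta'_\delta(X)$. For every $p$ we obtain
$$\limsup_{(x,\delta)\to(p,0)}\Big(\delta|\eta'_\delta(x)|+|\eta'_\delta(X)(x)-g'(p)|\Big)\le C_0a'(p),\qquad \limsup\Big|\int_{J_n}\eta'_{\delta_n}\Big|\le C_0a'(p). \tag{7}$$
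By compactness, $\delta|\eta'_\delta|$ and $\eta'_\delta(X)$ are uniformly bounded.

Since $a'=0$ on heavy orbits, $e_\delta:=\delta\sup_{r\le\sqrt\delta}|\eta'_\delta|$ tends to $0$. Put $r_\delta=\delta/\sqrt{\delta+e_\delta}$. Then
$$r_\delta\to0,\qquad\delta/r_\delta\to0,\qquad r_\delta\sup_{r\le r_\delta}|\eta'_\delta|\to0. \tag{8}$$
Define
$$\eta''_\delta=\frac a{2\pi}\big(\chi(r/r_\delta)-\chi(r)\big)d\varphi,\qquad\sigma_\delta=\frac a{2\pi}\,d\chi(r/r_\delta)\wedge d\varphi=m''_\delta\,\iota_Z\Omega.$$
Here $m''_\delta\ge0$. Finally set $\eta_\delta=\eta'_\delta+\eta''_\delta$, $m_\delta=m'_\delta+m''_\delta$ and $g=\limsup_{\delta\to0}\eta_\delta(X)$. Then $d\eta_\delta=S_\delta(\iota_X\mu')+\sigma_\delta$.

**Step 4: proof of (a)–(c).** By (6),
$$W:=W_{\delta,s}=(1-h)X+hZ+E,\qquad|E|\le C_0\delta, \tag{9}$$
where $0\le h\le1$ and $h$ is supported in $\{r\le r_\delta\}$. Together with the construction, this gives (a).

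By (8), $h\,\eta'_\delta(Z-X)\to0$ uniformly. So the first estimate of (7) also holds with $W$ in place of $X$. On $\{r\ge r_\delta/2\}$,
$$d\varphi(W)=(1-h)\,b(\varphi)+O(r)+O(\delta/r), \tag{10}$$
which is bounded. Near any point off the heavy orbits, $\eta''_\delta$ is eventually independent of $\delta$. This proves (b), and it proves (c) when $p$ is not on a heavy orbit.

If $p$ is on a heavy orbit, the projection of $J_n$ to the normal disc is almost straight. Its part between first entering and last leaving $\{r\le r_\delta\}$ has length at most $3r_\delta$, and $|d\theta|\le2/r_\delta$ on the support of $\eta''_\delta$. On each of the two remaining parts, $\theta$ changes by at most $2\pi$. This proves (c).

**Step 5: comparison with $\ell_\eta$.** We claim that every simple periodic orbit satisfies
$$\limsup_{\delta\to0}\Big|\int_\gamma\eta_\delta-\ell_\eta(\gamma)\Big|\le C_0\,\mu'(\gamma). \tag{11}$$
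By (1), (2) and (a), it suffices to compare $\int\beta\wedge d\eta_\delta$ with $\int\beta(X)\,d\hat\mu$.

Take Fermi coordinates along $\gamma$ for an orthonormal normal frame that rotates, relative to parallel transport, with speed at most $2\pi/T(\gamma)$. Near $\gamma$, let $2\pi\beta$ be the differential of their angular coordinate. Then $|\beta|\le C_0/\operatorname{dist}(\cdot,\gamma)$ and $|\beta(X)|\le C_0$ near $\gamma$, with $C_0$ independent of $\gamma$.

The contribution of $\mu'$ to $\int\beta\wedge d\eta_\delta$ is $\int(S^t_\delta\beta)(X)\,d\mu'$, where $S_\delta^t$ averages the pullbacks by $\Phi_{\delta v}^{-1}$. As in Step 3, the integrand is uniformly bounded, and on $\gamma$ it is bounded by $C_0$ for small $\delta$. Off $\gamma$ it converges pointwise to $\beta(X)$. The limiting error is therefore at most $C_0\mu'(\gamma)$.

For a heavy orbit other than $\gamma$, the error tends to $0$, because $\sigma_\delta\to\iota_X\mu''$ weakly. If $\gamma$ itself is heavy, then near $\gamma$ the form $\beta$ is cohomologous to $d\varphi/2\pi+e\,dt$ for a constant $e$. Its tube contributes $aeT$ to $\int\beta\wedge\sigma_\delta$. By (3), $\varphi$ stays bounded along the flow on the blown-up torus, so this torus also contributes $aeT$ to $\int\beta(X)\,d\hat\mu$. This proves (11).

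**Step 6: proof of (d).** By Step 4 and Fatou's lemma,
$$\limsup\Big|\int_{\gamma_n}\eta'_{\delta_n}-\int_\gamma\eta'_{\delta_n}\Big|\le C_0\,a'(\gamma)\,T(\gamma).$$
If $\gamma$ is not heavy, the corresponding difference for $\eta''_{\delta_n}$ tends to $0$, and (11) finishes the proof.

If $\gamma$ is heavy, then $\int_\gamma\eta''_\delta=0$, so we must show that $\int_{\gamma_n}\eta''_{\delta_n}\to0$. We may assume that $\gamma_n$ meets $\{r\ge r_{\delta_n}/2\}$. By (9), $|\dot r|\le C(r+\delta_n)$. Gronwall's inequality and (8) then give $\delta_n/r\to0$ uniformly on $\gamma_n$. The computation of (10) now gives
$$\dot\varphi_n=w_n\,b(\varphi_n)+o(1),\qquad0\le w_n\le1.$$
It suffices to prove that $\int w_n|b(\varphi_n)|\,dt\to0$. This is clear if $b\equiv0$.

Otherwise, pass to a subsequence with $\varphi_n\to\varphi_\infty$ uniformly and $w_n\to w$ weakly. Then $\dot\varphi_\infty=w\,b(\varphi_\infty)$, and the total change of $\varphi_\infty$ lies in $\pi\mathbb Z$. By uniqueness for this equation, $\varphi_\infty$ is either constant, or monotone and strictly between two consecutive zeros of $b$. In the second case it changes by less than $\pi$, so it is again constant. Hence $\int w_n|b(\varphi_n)|\to\int|\dot\varphi_\infty|=0$. ∎

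## 4. Proof of Theorem B

We use Hutchings' elementary spectral invariants $c_k(\lambda)\in(0,\infty)$, $k\ge1$. They are defined for all contact forms on closed 3-manifolds, are invariant under diffeomorphisms, and satisfy the following [Hu1, Theorems 1.14 and 1.19].

- **(E1)** $c_k(r\lambda)=rc_k(\lambda)$ for $r>0$, and $c_k(\lambda)\le c_k(e^h\lambda)$ for $h\ge0$.
- **(E2)** $c_k(\lambda)$ is a finite sum of periods of Reeb orbits. The set of such sums has measure zero [I, Lemma 2.2].
- **(E3)** $c_k(\lambda)^2/2k\to\int\lambda\wedge d\lambda$. This rests on the Weyl law of [CHR].

We also use the ball packing inequality behind the lower bound in (E3); see [Hu1, §§3–4] and [Hu2, §3]. If a finite disjoint union $\mathcal B$ of balls embeds symplectically in $((-\infty,0)\times M,d(e^s\lambda))$, then $c_k(\lambda)\ge c_k^{\rm Alt}(\mathcal B)$. The capacity on the right depends only on $\mathcal B$, and $c_k^{\rm Alt}(\mathcal B)^2/4k\to\operatorname{vol}(\mathcal B)$.

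A *standard box* is an open rectangular box in $(\mathbb R^3,dt+x\,dy)$. Let $B$ be a finite disjoint union of standard boxes. Filling most of $(-\infty,0)\times B$ by balls gives:

- **(E4)** For each $v<\operatorname{vol}(B)$ there is $k_0$, depending only on $B$ and $v$, such that $c_k(\lambda)^2\ge2kv$ whenever $k\ge k_0$ and $B$ embeds in $(M,\lambda)$ preserving the contact form.

**Lemma 4.1.** *Let $\lambda_s$, $0\le s\le\epsilon$, be a smooth path of contact forms. Let $K\in\mathbb R$ and $A>e^{|K|\epsilon}c_k(\lambda_0)$. Suppose that every closed orbit $\gamma$ of $\lambda_s$ of action at most $A$ satisfies $\int_\gamma\dot\lambda_s\le K\int_\gamma\lambda_s$. Then $c_k(\lambda_\epsilon)\le e^{K\epsilon}c_k(\lambda_0)$.*

*Proof.* The function $c(s)=c_k(\lambda_s)$ is continuous by Gray's theorem and (E1). It suffices to show that the upper right derivative of $\log c$ is at most $K$ wherever $c(s)<A$.

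Fix such an $s$, and fix $K'>K$. Let $R$ be the Reeb field of $\lambda_s$, let $h=\dot\lambda_s(R)$, and let $\mathcal P$ be the compact union of its closed orbits of action at most $A$. A long time average of $h$ has the form $h+Ru$ and is less than $K'$ on $\mathcal P$. Choose a smooth $w\ge0$, vanishing near $\mathcal P$, with $h+Ru<K'+w$.

Gray's isotopy, composed with the contact flow of $u$, identifies $\lambda_{s+t}$ with $e^{t(h+Ru)+O(t^2)}\lambda_s$. Hence, for small $t>0$,
$$c(s+t)\le e^{K't}\,c_k(e^{tw}\lambda_s).$$
For small $t$, all closed orbits of $e^{tw}\lambda_s$ of action at most $A$ lie near $\mathcal P$, so they are orbits of $\lambda_s$. By (E2) and continuity, $c_k(e^{tw}\lambda_s)=c(s)$. ∎

Take $\Omega=\lambda\wedge d\lambda$, fix $\kappa>0$, and apply Proposition 3.1. Put $\lambda_{\delta,s}=\lambda+s\eta_\delta$. Then
$$\lambda_{\delta,s}\wedge d\lambda_{\delta,s}=(1+sm_\delta)\,\lambda_{\delta,s}(W_{\delta,s})\,\Omega.$$
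By (a) and (b), there is $\epsilon_0>0$ such that $\lambda_{\delta,s}(W_{\delta,s})\ge\frac12$ for $s\le\epsilon_0$ and small $\delta$. These forms are contact, with Reeb direction $W_{\delta,s}$. Bounded convergence also gives
$$\int g\,\Omega=\lim\int\eta_\delta\wedge d\lambda=\int\eta\wedge d\lambda=\mu(M). \tag{12}$$

Let $v(\epsilon)$ be the supremum of the volumes of those finite disjoint unions of standard boxes that embed in $(M,\lambda_{\delta,\epsilon})$ for **all** sufficiently small $\delta$.

**Lemma 4.2.** *As $\epsilon\to0$, $\;v(\epsilon)\ge V+2\epsilon\mu(M)-o(\epsilon)$.*

*Proof.* Fix $\epsilon\le\epsilon_0$ and write $\lambda^\delta=\lambda_{\delta,\epsilon}$. Consider a compact Darboux box $D=Q_0\times[0,\tau]$ with $\mu$-null boundary, in which $\lambda=dt+x\,dy$ and $\mu=dt\otimes\nu$. Subdivide $Q_0$ into small rectangles $Q=[x_0,x_1]\times[y_0,y_1]$ with $\nu$-null boundaries.

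On $Q\times\{0\}$, let $u(x,y)$ be the integral of $\lambda^\delta$ along the broken line $(x_0,y_0)\to(x_0,y)\to(x,y)$. Then $\lambda^\delta|_Q=du+F\,dy$, where $F(x_0,y)=0$ and $\partial_xF>0$. The coordinates
$$x'=\frac{F(x,y)}{F(x_1,y)},\qquad y'=\int_{y_0}^yF(x_1,y'')\,dy''$$
identify $(Q,F\,dy)$ with a rectangle of area $\int_Qd\lambda^\delta$ carrying the form $x'dy'$.

Flow $Q$ by the Reeb field of $\lambda^\delta$ until it reaches $\{t=\tau\}$, and let $\tau_\delta:Q\to\mathbb R$ be the time needed. If $t'$ denotes Reeb time, then $\lambda^\delta=d(t'+u)+x'dy'$ on this tube. So the interior of the tube contains a standard box of area $\int_Qd\lambda^\delta$ and length $(\min\tau_\delta-\operatorname{osc}u)_+$. Let $\tau_Q$ be the lower limit of this length as $\delta\to0$.

The positive measures $dt\wedge d\lambda^\delta$ converge weakly to $\Omega+\epsilon\mu$. They give the tube mass $\tau\int_Qd\lambda^\delta$. Since $W_{\delta,\epsilon}\to X$,
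$$\liminf_{\delta\to0}\int_Qd\lambda^\delta\ge\operatorname{area}(Q)+\epsilon\nu(Q).$$

The time $\tau_\delta$ equals $\tau+o(1)$ plus $\epsilon$ times the integral of $\eta_\delta$ along the trajectory. Let $Q$ shrink to a point $z$. By (b) and (c),
$$\liminf\tau_Q\ge\tau-C\epsilon(\tau+4)\quad\text{for every }z,$$
$$\tau_Q\to\tau+\epsilon\int_0^\tau g(z,t)\,dt\quad\text{for Lebesgue almost every }z.$$
By Fatou's lemma, fine subdivisions give fixed standard boxes that embed disjointly for all small $\delta$. Up to an arbitrarily small loss, their total volume is at least
$$\int_D(1+\epsilon g)\,\Omega+\epsilon\,(1-C_D\epsilon)_+\,\mu(D),\qquad C_D=C(\tau+4)/\tau.$$

By the Vitali covering theorem, countably many disjoint boxes $D_i$ of this kind cover $(\Omega+\mu)$-almost all of $M$. Choose them independently of $\epsilon$. For any finite subfamily, the tubes above are disjoint when $\delta$ is small. Using (12),
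$$v(\epsilon)\ge V+\epsilon\mu(M)+\epsilon\sum_i(1-C_{D_i}\epsilon)_+\,\mu(D_i).$$
The last sum tends to $\mu(M)$ as $\epsilon\to0$. ∎

*Proof of Theorem B.* Let $K=\sup\ell_\eta(\gamma)/T(\gamma)$, which we may assume finite. Fix $\epsilon\le\epsilon_0$, $k$ and a large action bound $A$.

By (d), for small $\delta$ and all $s\le\epsilon$, every closed orbit $\gamma$ of $\lambda_{\delta,s}$ of action at most $A$ has $x:=\int_\gamma\eta_\delta/\int_\gamma\lambda\le K+2\kappa$. Therefore
$$\frac{\int_\gamma\eta_\delta}{\int_\gamma\lambda_{\delta,s}}=\frac{x}{1+sx}\le x\le K+2\kappa.$$
Lemma 4.1 gives $c_k(\lambda_{\delta,\epsilon})\le e^{(K+2\kappa)\epsilon}c_k(\lambda)$ for $\delta$ small, depending on $k$.

The threshold $k_0$ in (E4) does not depend on $\delta$. So for every $v<v(\epsilon)$ and all large $k$,
$$2kv\le e^{2(K+2\kappa)\epsilon}c_k(\lambda)^2.$$
By (E3), $v(\epsilon)\le e^{2(K+2\kappa)\epsilon}V$. Comparing with Lemma 4.2 as $\epsilon\to0$ gives $\mu(M)\le(K+2\kappa)V$. Now let $\kappa\to0$. ∎

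**Corollary 4.3.** *Let $(M,\lambda)$ be a closed contact 3-manifold.*

1. *There is a positive form for $M$. In particular, Theorem A holds for contact forms.*
2. *Let $\mu=\mu_0+h\,\lambda\wedge d\lambda$, where $\mu_0\ge0$ is invariant and $h$ is a smooth first integral. If $\mu$ has a primitive $\eta$ with $\ell_\eta\equiv0$, then $\int\eta\wedge d\lambda=\mu(M)\le0$.*

*Proof.* Part 1 follows from Proposition 2.1 and Theorem B. For part 2, take $K\ge\max|h|$. Then $\eta+K\lambda$ is a primitive of a nonnegative measure of mass $\mu(M)+KV$, and $\ell_{\eta+K\lambda}(\gamma)=KT(\gamma)$. Apply Theorem B. ∎

## 5. A lemma on annulus maps

Let $F$ be a diffeomorphism of $(\mathbb R/\mathbb Z)\times[0,R]$, with coordinates $(\theta,P)$, that preserves $dP\wedge d\theta$. Suppose a lift $\tilde F$ translates $\theta$ by $\alpha$ near $P=0$, and by $\rho<\alpha$ near $P=R$.

For $u=(p,q)\in\mathbb Z\times\mathbb Z_{>0}$, call $p/q$ the *slope* of $u$. A point $x$ has *type $u$* if $\tilde F^q(\tilde x)=\tilde x+(p,0)$. Its *action* is
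$$\mathcal A_u(x)=\int_JP\,d\theta-\int_{F^q(J)}P\,d\theta,$$
where $J$ is any arc from $\{P=0\}$ to $x$. The action is constant along the orbit of $x$.

**Lemma 5.1.** *Suppose that $u^+$ has slope greater than $\alpha$, and that $u^-$ and $u^0=u^-+u^+$ have slopes in $(\rho,\alpha)$.*

1. *Some point of type $u^-$ has nonnegative action.*
2. *Suppose all points of type $u^+$, if there are any, have positive action. Then for every $h>0$ there are points $x^-,x^0$ of types $u^-,u^0$ with $\mathcal A_{u^0}(x^0)\le\mathcal A_{u^-}(x^-)+h$.*

*Proof.* We use filtered Floer homology of contractible orbits on a 2-torus, with action $\int K\,dt-\int P\,d\theta$. The spectral invariant $c(K)$ of the fundamental class has these properties [Sch]:

- $c(K)$ is the action of a contractible 1-periodic orbit.
- If $h<c(K)$ is not such an action, then $HF^{(h,\infty)}(K)\neq0$.
- $c(K\#K')\le c(K)+c(K')$, where $K\#K'$ generates the composed flow.

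Also, $c(K)\ge0$ if $K$ vanishes at all times on a fixed noncontractible embedded circle, because such circles are heavy [EP].

Extend $F$ to $S^1\times\mathbb R$ by its two boundary rotations. The lift $\tilde F^q-(p,0)$ is generated by a time-periodic Hamiltonian $K_u$ with
$$K_u=(q\alpha-p)P\quad(P\le0),\qquad K_u=(q\rho-p)P+\text{const}\quad(P\ge R).$$
Its contractible 1-periodic orbits are the points of type $u$, and their Hamiltonian actions equal $\mathcal A_u$.

Fix $h>0$. In case 2, decrease $h$ below all actions of points of type $u^+$. Take $D$ large and $d>0$ small, and embed $S^1\times[-D,D]$ in a torus. Choose Hamiltonians $K^\pm$ on the torus that are functions of $P$ outside $S^1\times[0,R]$, as follows:

- $K^-=K_{u^-}$ for $P\in[-D,D]$, and $K^-<-h$ elsewhere.
- $K^+=K_{u^+}$ for $P\in[-d,D]$, and $K^+<h$ elsewhere. In addition, $K^+\le K_{u^+}$ for $P\in[-D,-d]$.

Outside $S^1\times[0,R]$ we have $K^-\#K^+=K^-+K^+$. The contractible orbits there are critical points. For both $K^-$ and $K^-\#K^+$, these have negative action.

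Both Hamiltonians vanish on $\{P=0\}$, so their spectral invariants are nonnegative. Hence
$$c(K^-)=\mathcal A_{u^-}(x^-)\ge0,\qquad c(K^-\#K^+)=\mathcal A_{u^0}(x^0)$$
for suitable points $x^-,x^0$. This proves 1. By the triangle inequality, 2 follows if $HF^{(h,\infty)}(K^+)=0$.

After a small perturbation inside $S^1\times(0,R)$, the generators of this group are exactly the contractible orbits in that annulus. We claim that Floer cylinders between them do not enter the complementary annulus.

By Stokes' theorem, the energy of the part of a cylinder between two regular levels $P_0<P_1$ of the complementary annulus is $n\,(K^+(P_1)-K^+(P_0))$. Here $n$ is, up to a fixed sign, the integral of $dt$ over the preimage of a level, and it is independent of the level. The $P\,d\theta$ terms vanish because the cylinder is null-homotopic.

The function $K^+$ is not monotone on the complementary annulus: it decreases near both ends, and $K^+(D)<0<K^+(-d)$. Energy is nonnegative, so $n=0$. Thus the cylinder has no energy in that annulus, which proves the claim.

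Our complex is therefore the full contractible Floer complex of $K_{u^+}$ on $S^1\times\mathbb R$. Its homology is invariant under compactly supported deformations of the Hamiltonian. Both slopes at infinity are negative, so $K_{u^+}$ deforms to a function of $P$ with negative derivative. That function has no contractible orbits, so the homology is zero. ∎

## 6. Proof of Theorem A

We may assume $M$ is connected. Put $\Omega=\lambda\wedge\omega$. If $f\equiv0$, then $\lambda$ is a positive form. If $f$ has no zero, Corollary 4.3 applies. So assume that $f$ is nonconstant and has a zero.

Suppose there is no positive form for $M$, and take $(\mu,\eta)$ from Proposition 2.1. For a smooth first integral $\psi$, put
$$I(\psi)=\int\psi\,\eta\wedge d\lambda.$$
Then $I(1)=\mu(M)=1$. The form $\psi\,d\lambda$ is closed, so Proposition 3.1 gives $I(\psi)=\int\psi fg\,\Omega$. Hence
$$|I(\psi)|\le C_1\sup|\psi f| \tag{13}$$
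for a constant $C_1$.

### 6.1. Cutting $M$ into pieces

For all small $e>0$, there is a closed 1-form on $\{|f|\le2e\}$ that is positive on $X$. We recall the argument, which comes from [CV].

Choose smooth functions $h_e$ vanishing on $[-2e,2e]$ and converging uniformly to the identity as $e\to0$. Then $[h_e(f)\omega]\to[f\omega]=0$. The classes $[h(f)\omega]$, with $h$ vanishing near $0$, form a finite-dimensional space. Subtracting small multiples of finitely many fixed such functions, we can arrange $[h_e(f)\omega]=0$. By Hodge theory, $(h_e(f)-f)\omega=d\alpha_e$ with $\alpha_e\to0$ uniformly. Then $\lambda+\alpha_e$ is the required form.

Fix such an $e<\max|f|$, with $2eC_1<1$ and with $\pm e$ regular values of $f$. By [CV, Theorem 3.3], the components of $\{|f|=e\}$ have disjoint collars $T^2\times J\subset\{e/2<|f|<2e\}$ in which $\lambda$ and $\omega$ are $T^2$-invariant. There $X=v(z)\in\mathbb R^2$, where $z$ is the coordinate on the interval $J$. We freely replace $J$ by subintervals.

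We may assume that each collar is of one of two kinds:

- *twisting*: $v\wedge v'\ne0$ everywhere;
- *constant*: $v'\equiv0$.

Indeed, $\lambda(v)=1$ and $\iota_Xd\lambda=0$ give $\lambda(v')=0$. So $v\wedge v'\equiv0$ implies $v'\equiv0$.

**Lemma 6.1.** *We can shrink the collars and modify $(\mu,\eta)$ so that, on each collar, $\mu=0$ and $\eta$ equals a constant 1-form $y$ on $T^2$. On twisting collars $y=0$. The modification keeps $\mu$ a probability measure, keeps $\ell_\eta\equiv0$, and does not change $I$.*

*Proof.* On a twisting collar, put $G(z)=\int_{T^2\times\{z\}}g$. The charged points form a null set in each torus, so $G$ is continuous by Proposition 3.1(b). By (d), $g$ has zero integral over every uncharged periodic orbit. Thus $G$ vanishes on the dense set of rational tori, and $G\equiv0$.

Write the $T^2$-average of $\eta$ as $y(z)+y_3(z)\,dz$. As distributions in $z$, we have $y(v)=G=0$. We also have $y'(v)=0$, because $\iota_Xd\eta=0$. Therefore $y(v')=0$, and so $y=0$. The average of $\mu$ then vanishes on the collar, and hence so does $\mu$.

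On a constant collar, choose $z_0<z_1$ in $J$. Let $\mu_1$ be the restriction of $\mu$ to $T^2\times(z_0,z_1)$, and let $\pi$ be the projection onto $T^2\times\{z_0\}$. Define a distributional 1-form $\zeta$ by
$$\int\zeta\wedge\sigma=\int\Big(\int_{z_0}^z\sigma_{(x,z')}(\partial_z,X)\,dz'\Big)d\mu_1(x,z).$$
We have $d\beta(\partial_z,X)=\partial_z(\beta(X))-X(\beta(\partial_z))$, and $\mu_1$ is invariant. So $\zeta$ is a primitive of $\mu_1-\pi_*\mu_1$.

The current $\zeta$ annihilates every $\sigma$ with $\iota_X\sigma=0$. If the collar contains periodic orbits, they have angular forms pulled back from the orbit space, with $\beta(X)=0$ and $\iota_Xd\beta=0$. Hence $\ell_\zeta\equiv0$. Replace $(\mu,\eta)$ by $(\mu-\mu_1+\pi_*\mu_1,\ \eta-\zeta)$, and shrink $J$ into $(z_0,z_1)$.

In both cases $\eta$ is now closed on the collar, so it equals $y+du$ there with $y$ constant. Subtract the differential of a cutoff of $u$ and shrink $J$ again. ∎

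Cut $M$ along one torus in each collar. This gives *contact pieces*, corresponding to the components of $\{|f|\ge e\}$, and *flat pieces*, corresponding to the components of $\{|f|\le e\}$.

A contact piece $N$, together with its collars, embeds in a closed contact manifold $N^\#$. To see this, note that near the boundary $\lambda=\lambda_1(z)dx_1+\lambda_2(z)dx_2+\lambda_3(z)dz$. The contact condition says that the curve $(\lambda_1,\lambda_2)$ turns monotonically about the origin. Prolonging this curve and cutting off $\lambda_3$ extends $\lambda$ over solid tori.

By Corollary 4.3, $N^\#$ has a positive form. Choose the cutting tori disjoint from the finitely many links involved. Then **every piece has a positive form**.

### 6.2. Irrational tori

**Proposition 6.2.** *On every collar, $y(X)=0$.*

*Proof.* This is known on twisting collars. On constant collars of rational slope, it follows from (2) and $\ell_\eta\equiv0$. So suppose that a cutting torus $\Sigma$ lies in a constant collar of irrational slope, and that $y(v)\ne0$.

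Let $N$ be a piece adjacent to $\Sigma$. By averaging near $\Sigma$ and interpolating with a cutoff in $z$, make its positive form $T^2$-invariant near $\Sigma$. After a rational perturbation, it defines a fibration $N_L\to S^1$ with connected fibre $S$. The return map $F$ preserves the finite area $\omega|_S$.

If $N_L$ has an interior periodic orbit, we can add it to $L$, which lowers $\chi(S)$. If $S$ is a disc, there is such an orbit by Brouwer's theorem. So we may assume that either $\chi(S)<0$, or $S$ is an annulus without interior periodic points.

**Case 1: $\chi(S)<0$.** We derive a contradiction from Lemma 5.1.

*The annular cover.* Replace $F$ by an iterate that preserves a component $\Gamma$ of $S\cap\Sigma$. Give $S$ a hyperbolic metric with geodesic boundary, and let $\hat S$ be the cover associated with $\pi_1(\Gamma)$. Adding ideal points makes $\hat S$ a closed annulus, and the lift $\hat F$ extends to it.

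One boundary circle of this annulus is $\Gamma$, and near it $\hat F$ is a rigid irrational rotation. On the other circle the rotation number is rational. This follows from the Nielsen–Thurston classification: it is the rationality of the fractional Dehn twist coefficient [HKM].

Remove this second circle. On what remains, choose smooth coordinates $(\theta,r)\in S^1\times[0,1)$ such that $\theta$ extends continuously to the closed annulus. The nearest point projection to $\Gamma$ is such a $\theta$.

Reverse $\theta$ if necessary, and pass to a higher iterate. Then a lift of $\hat F$ has irrational translation number $\alpha$ on $\Gamma$, and there are $\rho_1<\alpha$ and $r_0<1$ such that
$$\text{the lift increases }\theta\text{ by less than }\rho_1\text{ on }\{r\ge r_0\}. \tag{14}$$

The mapping torus $\hat N$ of $\hat F:\hat S\to\hat S$ covers $N_L$. It retracts onto a boundary torus $\hat\Sigma$, which finitely covers $\Sigma$. Types $(p,q)$ are classes in $H_1(\hat\Sigma)$, and $(\alpha,1)$ is the direction of $X$. Thus $y$ defines a linear function of $(p,q)$ with $y(\alpha,1)\ne0$.

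Choose $u^-$ and $u^+$ with slopes in $(\rho_1,\alpha)$ and $(\alpha,\infty)$ respectively. Take them so close to $\alpha$ that $y(u^-)$ and $y(u^+)$ are nonzero and have the same sign. Replace $u^-$ by a multiple, so that $u^0=u^-+u^+=(p^0,q^0)$ has slope below $\alpha$. Fix $0<\varepsilon<\frac13\min|y(u^\pm)|$.

Finally, choose $r_0<r_1<r_2<r_3<1$ such that
$$\hat F^j\{r\le r_0\}\subset\{r<r_1\}\quad(0\le j\le q^0),\qquad\hat F\{r\le r_2\}\subset\{r<r_3\}.$$

*A map of a compact annulus.* Apply Proposition 3.1 to the current pair $(\mu,\eta)$. We will take $\kappa$ small, $s$ large, and then $\delta$ small. The closed form
$$\omega_\delta=s^{-1}\omega+d\eta_\delta$$
has kernel spanned by $W_{\delta,s}$. The lifted return map $F_\delta$ of this field is defined on $\{r\le r_2\}$ and preserves $\omega_\delta$. It is $C^0$-close to $\hat F$, and equals $\hat F$ near $\Gamma$.

By isotopy extension and Moser's theorem, $F_\delta$ extends to an $\omega_\delta$-preserving diffeomorphism $F_0$ of $\{r\le r_3\}$ that is the identity near $r=r_3$.

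Let $\Theta$ be an $\omega_\delta$-preserving twist along the circles $r=\text{const}$, in the negative direction. Choose it to be the identity for $r\le r_1$ and to make $m$ full turns for $r\ge r_2$. For large $m$, the map $F'=F_0\circ\Theta$ satisfies (14). Indeed, on $\{r_0\le r\le r_2\}$ this follows from (14) for $F_\delta$, and on $\{r\ge r_2\}$ it follows from the size of $m$.

In suitable area coordinates for $\varsigma\omega_\delta$, where $\varsigma=\pm1$ is a fixed sign, $F'$ satisfies the hypotheses of §5 with $\rho<\rho_1$.

*The actions.* Let $x$ have type $u\in\{u^-,u^0,u^+\}$ for $F'$. By (14), after moving along its orbit we may assume $r(x)<r_0$. Join $\Gamma$ to $x$ by an arc in $\{r\le r_0\}$. The first $q^0$ iterates of this arc stay where $F'=F_\delta$. So $x$ lies on a closed orbit $\gamma$ of $W_{\delta,s}$ in $\hat N$. This orbit has bounded period and lies in a fixed compact set, independently of $\kappa$, $s$ and $\delta$.

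Let $\Lambda$ be a primitive of $\omega$ on $\hat N$ that restricts to zero on $\hat\Sigma$. The form $\eta_\delta$ is closed near $\hat\Sigma$, so there is a closed form $\xi_\delta$ on $\hat N$ with the same restriction to $\hat\Sigma$. Then $s^{-1}\Lambda+\eta_\delta-\xi_\delta$ is a primitive of $\omega_\delta$ that vanishes on $\hat\Sigma$. Stokes' theorem on the surface swept out by the arc gives
$$\mathcal A_u(x)=-\varsigma\int_\gamma\big(s^{-1}\Lambda+\eta_\delta-\xi_\delta\big).$$

The first term is $O(1/s)$. The second is $O(\kappa)$ for small $\delta$, by (d) and $\ell_\eta\equiv0$. By (a), $\int_\gamma\xi_\delta\to y(u)$. We can therefore arrange
$$|\mathcal A_u(x)-\varsigma y(u)|\le\varepsilon$$
for all points of the three types.

If $\varsigma y(u^\pm)<0$, this contradicts Lemma 5.1(1). If $\varsigma y(u^\pm)>0$, then Lemma 5.1(2) with $h=\varepsilon$ gives
$$\varsigma y(u^+)=\varsigma y(u^0)-\varsigma y(u^-)\le3\varepsilon,$$
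which contradicts the choice of $\varepsilon$. So Case 1 does not occur.

**Case 2: $S$ is an annulus without interior periodic points.** We use Franks' theorem [Fra]: for an area-preserving homeomorphism of the closed annulus isotopic to the identity, every rational number in the interior of the rotation interval is the rotation number of a periodic orbit.

It follows that $F^2$ has a single rotation number, which is irrational. In particular, $F$ cannot exchange the boundary circles, since that would make this number equal to its negative modulo $1$. Thus $N_L\cong T^2\times[0,1]$. The asymptotic cycle of every invariant probability measure on $N_L$ is a positive multiple of $v$.

Let $\beta_0$ be a closed form on $N_L$ whose class is nonzero and annihilates $v$. Cut it off to zero near the cutting tori, inside the collars, and call the result $\beta$. Since $\mu$ vanishes on the collars, $\int\beta(X)\,d\hat\mu=0$.

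Suppose the second boundary torus of $N_L$ comes from an orbit $\gamma\subset L$. The meridian of $\gamma$ is not parallel to the irrational vector $v$, so we can scale $\beta$ to be an angular form. Then
$$0=\ell_\eta(\gamma)=\pm\int_\Sigma y\wedge\beta_0,$$
which contradicts $y(v)\ne0$.

Hence $L=\emptyset$, and the second boundary torus is another cutting torus, with constant form $y_1$. Now $\int\eta\wedge d\beta=\int\beta(X)\,d\mu=0$ gives $y_1(v)=y(v)\neq0$, where we identify the homology of the two tori through $N$. So this torus also lies in a constant collar of irrational slope, and the whole argument applies to the next piece.

Continuing, we find that $M$ is a cyclic union of pieces $T^2\times[0,1]$. Its monodromy $\Psi\in SL_2(\mathbb Z)$ maps $v$ to a multiple of $v$, and $y(\Psi v)=y(v)\ne0$. Therefore $\Psi v=v$. Since $v$ has irrational slope, $\Psi$ is the identity.

Then $H_1(\Sigma;\mathbb R)$ injects into $H_1(M;\mathbb R)$, and the asymptotic cycle of $\mu$ is a positive multiple of $v$. This is impossible, because $\mu$ has a primitive. ∎

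### 6.3. End of the proof

Choose a smooth partition of unity $1=\psi_0+\sum_N\psi_N$, where $N$ runs over the contact pieces. Outside the collars, let $\psi_N$ be the indicator function of $N$. Inside the collars, let each function depend only on $z$. All these functions are first integrals, and $\psi_0$ is supported in $\{|f|\le2e\}$.

Extend $\psi_N\eta$ by zero to $N^\#$. Then
$$d(\psi_N\eta)=\iota_X(\mu|_N)+d\psi_N\wedge y.$$
By Proposition 6.2, the last term is annihilated by $\iota_X$. It is $T^2$-invariant, so it equals $h\,d\lambda$ for a smooth first integral $h$ supported in the collars.

Moreover $\ell_{\psi_N\eta}\equiv0$. Outside the collars this follows from locality. Inside them it follows from (2) and $y(X)=0$.

Corollary 4.3(2) now gives $I(\psi_N)\le0$. If $f<0$ on $N$, we first reverse the orientation and the sign of $\eta$, which leaves the measure and $I(\psi_N)$ unchanged. Using (13),
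$$1=I(1)\le I(\psi_0)\le2eC_1<1.$$
This contradiction shows that there is a positive form for $M$, and proves Theorem A. ∎

## 7. Proofs of the corollaries

*Proof of Corollary C.* Suppose there are finitely many simple orbits, and let $L$ be their union. There are at least two by [CH]. By Corollary 4.3, $M_L$ has a connected global section $S$. Its return map $F$ has no interior periodic point. If $\chi(S)\ge0$, then $S$ has at most two boundary components, so there are exactly two orbits.

Suppose $\chi(S)<0$. After passing to a finite cover of $S$ and an iterate of $F$, we may assume that $S$ has genus at least two. Collapse each boundary circle to a point. We obtain an area-preserving homeomorphism of a closed surface whose only periodic points are the collapsed circles.

By [L2], an orientation-preserving nonwandering homeomorphism of a closed surface of genus at least two, with finitely many periodic points, has an iterate that is isotopic to the identity relative to its fixed points. Take such an iterate $F^n$ that fixes all the collapsed circles.

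During the isotopy, a loop $\Gamma\subset\operatorname{int}S$ stays in $\operatorname{int}S$. It sweeps out the area $\int_{F^n(\Gamma)}\lambda-\int_\Gamma\lambda$. This is zero, because $F^*\lambda-\lambda$ is the differential of the return time. So the mean rotation vector vanishes, and the iterate is a Hamiltonian homeomorphism.

By [L1], a Hamiltonian homeomorphism of a closed surface of positive genus has infinitely many periodic points. This is a contradiction. ∎

*Proof of Corollary D.* A Birkhoff section of an aperiodic flow has no boundary, so it is a global section. By [CR, Theorem 3], an aperiodic SHS flow on a hyperbolic torus bundle would have no global section. Hence there is none.

By [CR, Remark 4.4], nondegeneracy enters [CR, Theorem 4] only through the two-or-infinity theorem for contact forms. Corollary C supplies that theorem in general. By [CHHL1], a contact form with exactly two simple orbits is nondegenerate and lives on $S^3$ or a lens space, so the rest of their argument applies unchanged. ∎
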